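\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\def\R{\mathbb R}\def\P{\mathbb P}\def\E{\mathbb E}\def\K{\mathbb K}
\def\B{\mathbb B}\def\M{\mathbb M}\def\F{\mathcal F}\def\G{\mathcal G}
\def\C{\mathcal C}\def\Q{\mathcal Q}\def\dd{{\rm d}}\def\Ad{{\rm Ad}}
\def\eps{\varepsilon}\def\fin{\hfill$\Box$\medskip}
\def\step#1{\medskip\noindent{\bf Step #1.}}

\begin{document}

\begin{center}
{\LARGE\bf On the absolute continuity of the invariant measure of the affine recursion on $\R^d$ in the critical and contractive cases}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\centerline{\bf\small Abstract}
Let $d\geq2$ and let $(A_n,B_n)_{n\geq1}$ be i.i.d.\ affine maps of $\R^d$ whose law $\mu$ is compactly supported and Zariski dense. When the top Lyapunov exponent is zero or negative, the chain
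\[X_{n+1}=A_{n+1}X_n+B_{n+1}\]
has a unique invariant Radon measure $m$. We prove that $m$ is absolutely continuous whenever $\mu$ is not purely atomic, however thin its continuous part may be. For finitely supported $\mu$, we compare the entropy $h$ of the random walk with $\chi=-\E\ln|\det A_1|$. In the plane, $m$ is absolutely continuous if $h>\chi$ and singular if $h<\chi$. In higher dimension, $m$ is absolutely continuous above an explicit threshold. No arithmetic or separation condition is imposed.

\medskip\noindent AMS classification: 60J05, 60B15, 60G30, 28A80.

\section{Introduction}

The behavior of the affine recursion $X_{n+1}=A_{n+1}X_n+B_{n+1}$ depends first on the sign of the top Lyapunov exponent $\gamma_1$ of the matrices $A_n$. When $\gamma_1<0$, there is a unique stationary law; see \cite{BP} and the book \cite{BDM}.

In the critical case $\gamma_1=0$, an infinite Radon measure takes its place. Its existence and uniqueness were proved on the line by Babillot, Bougerol and \'Elie \cite{BBE}, for a class of nonnegative matrices by Brofferio, Peign\'e and Pham \cite{BPP}, and for strongly irreducible and proximal matrices by Aoun, Brofferio and Peign\'e \cite{ABP1,ABP2}. Its behavior at infinity is studied in \cite{BPP,GMX}. These works do not assume that $(A_1,B_1)$ has a density, and they leave open whether the invariant measure has one.

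This question is already hard in the contractive case, where it includes the problem of Bernoulli convolutions. For finitely supported laws, much is known about the dimension of the stationary measure: see \cite{Ho,OAI,KK2} on the line, \cite{BHR,HR} in the plane and \cite{LPZ} in $\R^d$. Absolute continuity has been obtained for typical parameters, as in \cite{Sh}, or under arithmetic conditions with entropy well above the expected threshold, as in \cite{Bo,Va2,KK1}; see also \cite{ARW} for projections. We treat here arbitrary real parameters, in both the critical and the contractive case.

\medskip
We first fix the notation. Let $d\geq2$, let $|\cdot|$ be the Euclidean norm and $\B(r)$ the closed ball of radius $r$ centered at $0$. An element $g=(A,B)=(A(g),B(g))$ of the affine group $G$ is identified with the matrix $\left(\begin{smallmatrix}1&0\\B&A\end{smallmatrix}\right)$, and $\mathfrak n(g)=\max(\|g\|,\|g^{-1}\|)$. The $g_n=(A_n,B_n)$ are i.i.d.\ with law $\mu$. The products
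\[R_n=g_1\cdots g_n\qquad\text{and}\qquad L_n=g_n\cdots g_1\]
both have law $\mu^n$. Let $\gamma_1\geq\dots\geq\gamma_d$ be the Lyapunov exponents of the $A_n$, and set
\[\chi=-\sum_i\gamma_i=-\E\ln|\det A_1|,\qquad\rho=\sum_{i<j}(\gamma_i-\gamma_j).\]

\noindent{\bf Hypotheses H}\\
{\bf H1-} {\it The support of $\mu$ is a compact subset of $G$.}\\
{\bf H2-} {\it It generates a Zariski dense subgroup of $G$.}\\
{\bf H3-} $\gamma_1\leq0$.

\medskip
When $d=2$ and {\bf H3} holds, {\bf H2} amounts to the usual conditions: the linear parts are strongly irreducible and proximal, and the maps have no common fixed point. Under {\bf H}, there is a nonzero Radon measure $m$ with $\mu*m=m$, unique up to a constant. It is infinite exactly when $\gamma_1=0$ \cite{BP,ABP2}.

If $\mu$ is purely atomic with finite Shannon entropy $H(\mu)$, we set $h=\lim H(\mu^n)/n$. If $\mu$ is not purely atomic, we set $h=+\infty$. In both cases
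\begin{equation}\label{smb}
-\tfrac1n\ln\mu^n\{R_n\}\longrightarrow h\quad\text{in probability.}
\end{equation}
In the first case this is the Shannon theorem of \cite{KV}. In the second, the mass of the atomic part of $\mu^n$ tends to $0$.

Our main result is the following.

\begin{theo}\label{main}
Assume hypotheses {\bf H}. The invariant measure $m$ is absolutely continuous with respect to the Lebesgue measure in each of the following cases:
\begin{enumerate}
\item[{\rm(a)}] $\mu$ is not purely atomic;
\item[{\rm(b)}] $d=2$, $H(\mu)<+\infty$ and $h>\chi$;
\item[{\rm(c)}] $H(\mu)<+\infty$ and $h\geq\chi+\rho$.
\end{enumerate}
In the other direction,
\begin{enumerate}
\item[{\rm(d)}] if $\mu$ is finitely supported and $h<\chi$, then $m$ is singular.
\end{enumerate}
\end{theo}

In (a), the law $\mu$ may be carried by a set of dimension zero. For such laws on ${\rm SL}_2(\R)$, Hochman and Solomyak \cite{HS} asked whether the stationary measure at least has full dimension. Assertions (b) and (d) give the exact threshold for finitely supported laws in the plane. We do not settle the case $h=\chi$, the range $\chi<h<\chi+\rho$ when $d\geq3$, or the case of purely atomic laws of infinite entropy.

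\begin{coro}
Suppose that finitely many affine contractions $(A_i,B_i)$ of $\R^2$ satisfy {\bf H2} and freely generate a semigroup. If $\sum_i|\det A_i|>1$, their attractor has positive area.
\end{coro}
Indeed, weights proportional to $|\det A_i|$ give $h-\chi=\ln\sum_i|\det A_i|$.

\medskip
The proof has two parts. In Section \ref{sec3} we establish an alternative: either the whole entropy of $R_n$ is visible at scale $1$ in $G$, or the ellipsoids $R_n\B(1)$ of a given shape are spread almost evenly in space. The passage from entropy to smoothness follows Hochman \cite{Ho}, and the way perturbations line up is inspired by the exponential drift of Benoist and Quint \cite{BQ1}. The idea of letting many blocks of a word act at one common scale comes from the work on self-similar measures \cite{Va2,KK1,OAI,KK2}; the last two papers removed the separation condition from the dimension formula on the line. Here we use Zariski density to prevent cancellations between blocks.

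In Section \ref{sec4} we deduce an $L^2$ contraction at high frequencies, in the spirit of Tsujii's transversality method \cite{Ts} and of Haagerup's inequality \cite{Ha}. We iterate it along blocks of increasing length, which absorb the excursions of the critical chain.

\section{Products of random matrices and entropy}

The letters $C$ and $\kappa$ denote large and small positive constants, whose values may change from line to line.

\subsection{On products of random matrices}

Let $(M_i)$ be one of the sequences $(A_i^{\pm1})$, $({}^tA_i^{\pm1})$, acting on $\wedge^j\R^d$ with $1\leq j<d$, or on $\mathfrak{sl}_d$ by conjugation. Let $\gamma$ be its top exponent. By {\bf H2}, these actions are strongly irreducible and proximal, and $\gamma_1>\dots>\gamma_d$. In particular $\gamma_d<0$. We use the following classical facts \cite[Chapters 4, 10, 13, 14]{BQ2}. They are uniform in the unit vector $v$ and the unit linear form $\phi$.

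\medskip\noindent{\bf F1-} For each $\eps>0$, the probability that $\big|\ln|\phi(M_n\cdots M_1v)|-n\gamma\big|\geq\eps n$ is exponentially small in $n$. The same holds for $|M_n\cdots M_1v|$ and for $\|M_n\cdots M_1\|$.

\medskip\noindent{\bf F2-} The sequence $\ln|M_n\cdots M_1v|-n\gamma$ stays at bounded distance from a martingale with bounded increments. By Azuma's inequality,
\[\P\Big(\max_{k\leq n}\big|\ln|M_k\cdots M_1v|-k\gamma\big|\geq t\Big)\leq Ce^{-\kappa t^2/n}.\]
Moreover $\ln\|A_n\cdots A_1\|$ satisfies the central limit theorem with positive variance.

\medskip\noindent{\bf F3-} Let $e(M)$ be the major axis of the ellipsoid $M\B(1)$. Then $e(M_1\cdots M_n)$ converges a.s., at an exponential rate at least equal to the gap between the first two exponents. The law of the limit gives no mass to hyperplanes.

\medskip
Since $|B(R_n)|\leq Cn\max_{k<n}\|A_1\cdots A_k\|$, {\bf F2} and {\bf H3} give
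\begin{equation}\label{transl}
\P\big(|B(R_n)|\geq Cne^t\big)\leq Ce^{-\kappa t^2/n}\qquad(t>0).
\end{equation}
We also use a theorem of Benoist and Bru\`ere \cite[Theorem 1.3(a)]{BB}. If a compactly supported Zariski dense law on $G$ has nonnegative smallest exponent, then the Ces\`aro means of the laws of its walk on affine hyperplanes tend vaguely to $0$. This applies to the law of $g_1^{-1}$. The hyperplane $g^{-1}\{x_i=0\}$ is at distance at most $|B|/|{}^tAe_i|$ from $0$, where $(e_i)$ is the canonical basis. Hence, for all $\eps>0$,
\begin{equation}\label{bb}
\frac1n\sum_{k<n}\P\big(\|A(R_k)\|>\eps\|R_k\|\big)\longrightarrow0.
\end{equation}

\subsection{On entropy at a fixed scale}

Until the end of Section \ref{sec3} we treat two situations at once, writing $g_i,R_n,L_n,\mu,h$ in both.
\begin{itemize}
\item In the {\it affine case}, the group is $G$ and the steps are the maps $(A_i,B_i)$.
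\item In the {\it unimodular case}, $d=2$ and $H(\mu)<+\infty$. The group consists of the $2\times2$ matrices of determinant $\pm1$. The steps are either the $A_i/\sqrt{|\det A_i|}$ or their inverses, so the exponents are $\pm\rho/2$.
\end{itemize}

Fix a Euclidean norm on the Lie algebra $\mathfrak g$, and let $\dd$ be the associated left invariant distance (infinite between different components). For $\ell\geq0$, choose a maximal $2^{-\ell}$-separated set, and let $[g]_\ell$ be a Borel choice of a point of this set nearest to $g$. We write $[g]=[g]_0$ and call the level sets {\it cells}. We do the same in ${\rm GL}_d(\R)$, and in the affine case we include $[A(g)]$ in the data $[g]$. Set
\[H_n=H([R_n]),\qquad\bar H_n=H([A(R_n)]).\]

The Haar measure of $\{\mathfrak n\leq L\}$ grows polynomially, so a left translate of this set meets at most $(2L)^C$ cells. Conditioning on the integer part of $\ln\mathfrak n$, we obtain for any bounded random $g$ and any $\F$-measurable $g'$
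\begin{equation}\label{near}
H([g]\mid\F)\leq C+C\,\E\ln\mathfrak n(g'^{-1}g).
\end{equation}
In particular $H_n\leq Cn$, and a deterministic left translation changes $H([g])$ by at most $C$.

\begin{lemma}\label{parent}
As $K\to+\infty$, we have $\sup_NH([R_N]\mid[R_{N+K}])=o(K)$.
\end{lemma}
\noindent{\bf Proof.} Consider the affine case. Write $g=s(g)k(g)$, with $s(g)$ lower triangular with positive diagonal and $k(g)\in{\rm O}(d)$. Let $\Delta={\rm diag}(1,e^{\gamma_1},\dots,e^{\gamma_d})$. We claim that, uniformly in $k\in{\rm O}(d)$,
\begin{equation}\label{iwa}
\E\ln\mathfrak n\big(s(kR_K)\Delta^{-K}\big)=o(K).
\end{equation}
Let $(s_{ij})$ be the linear part of $s(kR_K)$. The product $s_{11}\cdots s_{jj}$ is the norm of the exterior product of the first $j$ rows of $kA(R_K)$. For $i>j$, the minor $s_{11}\cdots s_{j-1,j-1}s_{ij}$ is bounded by $\|\wedge^jA(R_K)\|$. By {\bf F1} and the law of large numbers for the determinant, $s_{jj}=e^{K\gamma_j+o(K)}$ and $|s_{ij}|\leq e^{K\gamma_j+o(K)}$ in probability. With (\ref{transl}) and the deterministic bound $CK$ on the integrand, this proves (\ref{iwa}).

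Let $g'$ be a fixed point of the cell of $R_{N+K}$, and $b=R_N^{-1}R_{N+K}$. Then $s(g')=s(R_{N+K})z$, with $z$ lower triangular and $\mathfrak n(z)\leq C$. Thus
\[s(g')\Delta^{-K}=s(R_N)\cdot s(k(R_N)b)\Delta^{-K}\cdot\Delta^Kz\Delta^{-K}.\]
The last factor and its inverse are bounded, because the diagonal of $\Delta$ is nonincreasing. We conclude by (\ref{near}) and (\ref{iwa}). The unimodular case is identical, with $\Delta={\rm diag}(e^{\rho/2},e^{-\rho/2})$.\fin

It follows that, uniformly in $N$,
\[H_K-C\leq H([R_{N+K}]\mid[R_N])\leq H_{N+K}-H_N+o(K).\]
Hence the limit $h_*=\lim H_n/n$ exists. Summing over $N$ gives, for every $M\geq0$,
\begin{equation}\label{mean}
\limsup_{N_0\to+\infty}\frac1{N_0}\sum_{N_0\leq N<2N_0}H([R_{N+M+K}]\mid[R_{N+M}])\leq H_K+o(K),
\end{equation}
where $o(K)$ does not depend on $M$.

For a bounded random element $\tau$ independent of $R_K$, set $I_K(\tau)=H([\tau R_K])-H_K$. If $\tau_1,\dots,\tau_q$ are independent and lie in one abelian subgroup, then
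\begin{equation}\label{kv}
I_K(\tau_1\cdots\tau_q)\leq I_K(\tau_1)+\dots+I_K(\tau_q)+Cq.
\end{equation}
This is a form of the Kaimanovich--Vershik inequality \cite{KV}. To check it, let $u$ be independent and uniform on the unit ball of the group, and put $Y=R_Ku$. The differential entropy of $gu$ for the left Haar measure is $H([g])+O(1)$. So $I_K(\tau)$ is, up to $O(1)$, the mutual information $I(\tau;\tau Y)$. Finally
\[I(\tau_1\tau_2;\tau_1\tau_2Y)=I(\tau_1;\tau_2\tau_1Y)+I(\tau_2;\tau_2Y)\leq I(\tau_1;\tau_1Y)+I(\tau_2;\tau_2Y).\]

\subsection{On the adjoint action}

A perturbation $e^U$ placed to the left of a product $P$ is seen on its right as $\exp(\Ad(P^{-1})U)$. We now measure this amplification.

In the affine case, $U\in\mathfrak g$ is a vector field $U(x)=U_1x+U_0$, and we write $U_1=\lambda I+U^\circ$ with $U^\circ$ traceless. For $P=(A,B)$,
\begin{equation}\label{ad}
\Ad(P^{-1})U:\ x\mapsto A^{-1}U(Px)=(\lambda I+A^{-1}U^\circ A)x+A^{-1}(\lambda B+U^\circ B+U_0).
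\end{equation}
Let $\dd^\circ$ be the left invariant distance between the images in ${\rm PGL}_d(\R)$. We set $w(P)=\|A^{-1}\|$ and
\[|U|_P=w(P)\big(\|U\|+\|P\|\,\|U^\circ\|\big),\qquad\dd_P=w(P)\big(\dd+\|P\|\,\dd^\circ\big).\]
In the unimodular case we set $w(P)=\|P\|^2$, $|U|_P=w(P)\|U\|$ and $\dd_P=w(P)\,\dd$.

In both cases, there is $r_0\in(0,1)$ such that $\dd_P(a,a')$ and $|\log(a^{-1}a')|_P$ are comparable, uniformly in $P$, when $\dd(a,a')\leq3r_0$. Multiplying $P$ by $q$ on either side changes $w(P)$, $|\cdot|_P$ and $\dd_P$ by a factor at most $\mathfrak n(q)^2$. Furthermore
\begin{equation}\label{upper}
\|\Ad(P^{-1})U\|\leq C\big(|U|_P+\|P^{-1}\|\,\|U\|\big),\qquad\|L_M^{-1}\|\leq C\sum_{k=0}^Mw(L_k).
\end{equation}
In the affine case, the second bound comes from $L_M^{-1}(0)=-\sum_{k\leq M}A_1^{-1}\cdots A_k^{-1}B_k$.

\begin{lemma}\label{hash}
There exist $C,\kappa,n_0$ such that, for all $n\geq n_0$, all $P$, and all $U,V\in\mathfrak g$ with $U\neq0$,
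\[\P\big(\|\Ad((R_nP)^{-1})U-V\|\leq e^{-Cn}|U|_P\big)\leq e^{-\kappa n}\leq\tfrac12.\]
\end{lemma}
The proof is postponed to the Appendix.

\begin{lemma}\label{flat}
\begin{enumerate}
\item[{\rm(i)}] $\frac1M\ln w(L_M)$ converges a.s.\ to a positive constant.
\item[{\rm(ii)}] For all $x>0$, we have $\E\sum_Mw(L_M){\bf1}_{[w(L_M)\leq x]}\leq Cx$.
\item[{\rm(iii)}] The variables $\|L_M^{-1}\|/w(L_M)$ are tight.
\item[{\rm(iv)}] There is a random unit vector $X\in\mathfrak g$, with $X^2=0$, such that
\[\delta_M=\sup\big\{{\rm dist}(\Ad(L_M^{-1})U,\R X):|U|_{L_M}\leq1\big\}\]
satisfies $\frac1n\sum_{M<n}\P(\delta_M>\eps)\to0$ for all $\eps>0$. In the affine case, $X$ is a constant vector field and its law gives no mass to linear hyperplanes of $\R^d$.
\end{enumerate}
\end{lemma}
\noindent{\bf Proof.} The limit in (i) is $-\gamma_d$ or $\rho$. Applying {\bf F1} to a singular vector of the linear part of $P$, we get, uniformly in $P$,
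\[\P\big(w(L_kP)\leq e^{\kappa k}w(P)\big)\leq Ce^{-\kappa k}.\]
By the strong Markov property, the mean number of visits of $w(L_M)$ to $[y,2y]$ is bounded uniformly in $y$. This gives (ii). The same estimate shows that $w(L_{M-k})\leq e^{-\kappa k}w(L_M)$ for all $k_0\leq k\leq M$, with probability at least $1-Ce^{-\kappa k_0}$. With (\ref{upper}), this gives (iii).

Let $e$ be the limit of the major axes of the linear parts of $L_M^{-1}$, given by {\bf F3}. In the unimodular case, take for $X$ a unit nilpotent matrix with image $e$. Every cluster point of $\Ad(L_M^{-1})/\|L_M\|^2$ has image $\R X$.

In the affine case, take for $X$ a unit constant field along $e$, and write $L_M=(A,B)$. If $|U|_{L_M}\leq1$, the linear part in (\ref{ad}) has norm at most $C/w(L_M)+C\|A\|/\|L_M\|$. It is controlled by (i) and (\ref{bb}). The component orthogonal to $e$ of the constant part is at most $Ce^{-\kappa M}(1+|B|)$ for large $M$, by {\bf F3}. It is controlled by (\ref{transl}).\fin

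\section{An alternative for the entropy of the walk}\label{sec3}

The aim of this section is the following statement.

\begin{prop}\label{alt}
Assume $h_*<h$. In the affine case, $\liminf_K(H_K-\bar H_K)/K\geq\chi$. In the unimodular case, $h_*\geq\rho$.
\end{prop}

The entropy of $R_n$ that is missed at scale $1$ may sit at arbitrarily small scales. We first bring part of it back into a controlled range. We then use it to smooth the walk along one-parameter subgroups.

\subsection{On the entropy hidden at small scales}

\begin{lemma}\label{hidden}
Assume $h_*<h$. There exist $\kappa_1>0$ and arbitrarily large $\ell$ such that $H([R_N]_\ell\mid[R_N])\geq\kappa_1\ell$ for all large enough $N$.
\end{lemma}
\noindent{\bf Proof.} Fix $\beta\in(h_*,h)$. For large $n$, set
\[Q=\lceil e^{\beta n}\rceil,\qquad r=e^{-C_0n},\qquad\ell=\lceil C_1n\rceil,\]
where $C_0$, and then $C_1$, are large constants. A {\it list} is a family $(a^1,\dots,a^Q)$ of independent variables of law $\mu^n$. Given $P$, link two indices when $\dd_P(a^i,a^{i'})\leq r$, and call the connected components {\it $P$-clusters}. For $\dd_P$, they have diameter at most $Qr$ and mutual distances greater than $r$. Entropies of partitions of $\{1,\dots,Q\}$ refer to the uniform measure.

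Let $\C_0$ be the partition into $I$-clusters, and $\C_\infty$ the partition according to the value of $a^i$. By (\ref{smb}), the probability that $a^1$ occurs twice in the list tends to $0$. Hence $\E H(\C_\infty)=\beta n+o(n)$.

Suppose first that $\E H(\C_0)\geq n(\beta+h_*)/2$. Realize $R_n$ as a uniformly chosen entry of a list. Given the list and any fixed $g$, the value $[gR_n]_\ell$ determines the atom of $\C_0$. So
\[H([gR_n]_\ell\mid[gR_n])\geq\E H(\C_0)-H_n-C\geq\kappa n,\]
and we conclude by conditioning on $g=R_{N-n}$. From now on, we assume
\begin{equation}\label{deep}
\E H(\C_\infty)-\E H(\C_0)\geq n(\beta-h_*)/3.
\end{equation}

\step1 {\it Construction of two coupled products.}

We define $P_j,P_j',P_j^*$, all equal to $I$ for $j=0,1$, by
\[P_{j+1}=a_jc_jP_j,\qquad P'_{j+1}=a'_jc_jP'_j,\qquad P^*_{j+1}=a^*_jc_jP^*_j\qquad(j\geq1).\]
For any list, let $\C_j$ be the join of its partitions into $P_i^*$-clusters, for $0\leq i\leq j$.

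At stage $j$ we draw a fresh list. The stage is {\it splitting} if $\C_j\neq\C_{j-1}$ for this list. It is {\it active} if it is splitting, if fewer than $Q^2$ earlier stages were active, and if
\begin{equation}\label{small}
\|\Ad((cP_j^*)^{-1})\log(a^{-1}a')\|\leq Q^{-2}
\end{equation}
for all $c\in{\rm supp}\,\mu^n$ and all entries $a,a'$ in a common atom of $\C_{j-1}$.

At an inactive stage, $a_j=a_j'=a_j^*$ is a uniformly chosen entry. At an active stage:
\begin{enumerate}
\item we draw an atom of $\C_{j-1}$, with probability proportional to its size;
\item in each atom of $\C_j$ inside it, we draw uniformly one entry, called a candidate; $a_j^*$ is the first candidate;
\item we draw $a_j$ and $a_j'$ independently among the candidates, with probabilities proportional to the sizes of their atoms.
\end{enumerate}
In both cases we then draw $c_j$ with law $\mu^n$, independently of all that precedes.

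The entry $a_j$ is always uniform in its list, so $a_1,c_1,a_2,c_2,\dots$ are i.i.d.\ with law $\mu^n$. By left invariance and (\ref{small}), the distance $\dd(P_j,P_j^*)$ increases only at active stages, and by at most $Q^{-2}$ each time. The same holds for $P'_j$. Hence
\begin{equation}\label{close}
\dd(P_j,P_j^*)\leq1\quad\text{and}\quad\dd(P'_j,P_j^*)\leq1\qquad\text{for all }j.
\end{equation}
Let $\F$ be generated by all the draws except those of item 3. The $P_j^*$ are $\F$-measurable, and the draws of item 3 are independent given $\F$.

The list of stage $j$ is independent of $P_0^*,\dots,P_j^*$. To compute the expectation of a function of these data, we may therefore replace that list by a {\it test list}, independent of the whole construction and the same for all $j$.

\step2 {\it With probability $1-o(1)$, every splitting stage is active.}

The test list splits at most $Q$ times. So the mean number of splitting stages is at most $Q$, and there are more than $Q^2$ of them with probability at most $1/Q$.

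Let $a\neq a'$ be entries of the test list in a common atom of $\C_{j-1}$, and $U=\log(a^{-1}a')$. Then $|U|_{P_i^*}\leq CQr$ for all $i<j$. By (\ref{upper}) and (\ref{close}), the left side of (\ref{small}) is at most
\[C^n\Big(Qr+\|U\|\sum_{i\geq0}w(P_i){\bf1}_{[w(P_i)\|U\|\leq CQr]}\Big).\]
This bound does not depend on $j$. By Lemma \ref{flat}(ii), its mean given the test list is at most $C^nQr$. Apply Markov's inequality, and sum over the $Q^2$ pairs and the at most $Q$ splitting times. The mean number of splitting stages that violate (\ref{small}) is at most $C^nQ^6r$. This tends to $0$ if $C_0$ is large.

\step3 {\it The draws of item 3 carry information of order $n$.}

Let $\iota_j\in[0,\ln Q]$ be the logarithm of the ratio of the sizes of the atoms of $\C_{j-1}$ and $\C_j$ containing $a_j$. Set $\Sigma=\sum_{j\leq T}\iota_j$. Given the past, the mean of $\iota_j$ is the mean of $H(\C_j)-H(\C_{j-1})$ over the test list, and these differences telescope.

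Since $w(P_j^*)\to+\infty$ a.s., the partitions of the test list end up equal to $\C_\infty$. By (\ref{deep}), we may fix $T$ with $\E\Sigma\geq\kappa n$. Telescoping also shows that $\sum_{i>j}\iota_i$ has mean at most $\ln Q$ given the first $j$ stages. Hence $\E\Sigma\leq\ln Q$ and $\E\Sigma^2\leq3(\ln Q)\,\E\Sigma$. By the Paley--Zygmund inequality and Step 2,
\begin{equation}\label{pz}
\P\Big(\sum_{j\leq T,\ j\text{ active}}\iota_j\geq\kappa n\Big)\geq\kappa.
\end{equation}

\step4 {\it Different draws give distant products.}

Suppose that $j\leq T$ is the last index with $a_j\neq a_j'$. Put $U=\log(a_j^{-1}a_j')$ and $Y=\Ad((c_jP_j)^{-1})U$. Then
\[\dd(P_{T+1},P'_{T+1})=\dd(a_jc_jP_j,a_j'c_jP_j')=\dd(e^{-Y},P_j^{-1}P_j').\]
By (\ref{small}) and (\ref{close}), $\|Y\|\leq CQ^{-2}$. So if the last distance is at most $2^{1-\ell}$, then $Y$ lies in a ball of radius $C2^{-\ell}$ which is determined before $c_j$ is drawn. Also $|U|_{P_j}\geq\kappa r$, because $a_j$ and $a'_j$ lie in different $P_j^*$-clusters. If $C_1$ is large, Lemma \ref{hash} applied to $c_j$ gives
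\begin{align*}
\P\big((a_j)_{j\leq T}\neq(a'_j)_{j\leq T},\ \dd(P_{T+1},P'_{T+1})\leq2^{1-\ell}\big)
&\leq e^{-\kappa n}\sum_{j\leq T}\P(a_j\neq a_j')\\
&\leq e^{-\kappa n}\ln Q.
\end{align*}
Here we used $\P(a_j\neq a'_j)\leq\E(1-e^{-\iota_j})\leq\E\iota_j$.

Let $\pi$ be the probability that $\dd(P_{T+1},P'_{T+1})\leq2^{1-\ell}$, given $\F$ and $(a_j)$. Under this conditioning, the two sequences coincide up to time $T$ with probability $\exp(-\sum_{\rm active}\iota_j)$. With (\ref{pz}), we get $\E(-\ln\pi)\geq\kappa n$.

Therefore $H([gP_{T+1}]_\ell\mid\F)\geq\kappa n$ for every $g$, whereas $H([gP_{T+1}]\mid\F)\leq C$ by (\ref{close}). Since $P_{T+1}$ has law $\mu^{2nT}$, conditioning on $g=R_{N-2nT}$ proves the lemma.\fin

\subsection{On perturbations that do not increase the entropy}

\begin{lemma}\label{invisible}
Assume $h_*<h$. There exist $C,\kappa$ and a sequence $\eps_K\to0$ such that, for all $K,J\geq1$, the vector $X$ of Lemma \ref{flat} has the following property with probability at least $1/2$. On some probability space, there are a bounded real variable $t$ and $\sigma$-algebras $\F_0\subset\dots\subset\F_J$ such that:
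\begin{enumerate}
\item[{\rm(i)}] $H([e^{tX}b]\mid\F_0)\leq H_K+\eps_KK$, where $b$ is independent with law $\mu^K$;
\item[{\rm(ii)}] $|t-\E(t\mid\F_j)|\leq C2^{-j}$ and $\E\,{\rm Var}(t\mid\F_j)\geq\kappa4^{-j}$ for $0\leq j\leq J$.
\end{enumerate}
\end{lemma}
\noindent{\bf Proof.} Given $K$ and $J$, we choose $\eps$ small, then $\ell$ large as in Lemma \ref{hidden}, then $N_0$ large. The constants $C_2,C_3,k,\eta,C_\eta$ below depend only on $\mu$.

\step1 {\it Choice of a trajectory $(L_M)$.}

Let $M_0=\lceil C_2\ell\rceil$, and let $\eta>0$ be the constant of Step 2. Call $M$ {\it good} if
\[w(L_M)\geq1,\qquad\|L_M^{-1}\|\leq C_\eta w(L_M),\qquad\delta_M\leq\eps.\]
By Lemma \ref{flat}, with probability at least $3/4$, we have $w(L_M)\geq2^\ell$ for all $M\geq M_0$, and all but $\eta M_0$ of the $M<M_0$ are good.

Take $M$ and $N$ uniform in $[0,M_0)$ and $[N_0,2N_0)$. Given them, take independent $a,p,b$ with laws $\mu^N,\mu^{n_0},\mu^K$, and set $Z=apL_M$. For each fixed trajectory, $H([Zb]\mid[Z],M,N)\geq H_K-C$. By (\ref{mean}), the mean of this quantity over the trajectory is at most $H_K+o(K)$. By Markov's inequality, with probability at least $3/4$,
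\begin{equation}\label{inv}
H([Zb]\mid[Z],M,N)\leq H_K+o(K).
\end{equation}
We fix a trajectory with all these properties. This fixes $X$.

\step2 {\it The variable $a$ branches at every scale.}

For the distance $\dd_M=\dd+\dd_{L_M}$, the Haar measure of a ball of radius $r\leq3r_0$ is comparable to $v_Mr^{\dim\mathfrak g}$ for some $v_M>0$, uniformly in $M$. Choose maximal $r_02^{-j-3}$-separated sets, for $j$ in a large finite range. Send each point to the nearest point of the finest set, then to the nearest point of the next one, and so on. This gives nested partitions $\Q_{M,j}$ whose atoms have diameter at most $r_02^{-j}$. By the volume estimate, a set of diameter $r_02^{-j}$ meets at most $C^{i+1}$ atoms of $\Q_{M,j+i}$.

For fixed $N$, let $f(M,j)=H(\Q_{M,j}(a))$. Comparing diameters, we obtain
\begin{gather*}
f(M,j)\leq H_N+C(M+j+1),\qquad f(M+k,j)\leq f(M,j+C_3k)+C,\\
f(M,j)\geq H_N+\kappa_1\ell-C\quad\text{for }M\geq M_0.
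\end{gather*}
The last bound uses Lemma \ref{hidden}. Sum the second inequality over $M<M_0$ and telescope. For $j\leq J$ and $\ell$ large,
\[\frac1{M_0}\sum_{M<M_0}\big(f(M,j+C_3k)-f(M,j)\big)\geq\frac{\kappa_1k}{2C_2}-C.\]
Let $a'$ be a conditionally independent copy of $a$ given $\Q_{M,j}(a)$. Conditioning on $a'$ shows that each term of this sum is at most $C+Ck\,\P(\dd_M(a,a')\geq r_02^{-j-C_3k})$. So we can fix $k$, and then $\eta>0$, such that, with $M$ and $N$ random,
\begin{equation}\label{branch}
\P\big(\dd_M(a,a')\geq r_02^{-j-C_3k}\big)\geq2\eta\qquad(j\leq J).
\end{equation}

\step3 {\it Definition of $t$.}

Let $\F_j$ be generated by $M,N,p$ and $\Q_{M,j}(a)$. If $M$ is not good, set $t=0$. If $M$ is good, let $a_0$ be a fixed point of the atom $\Q_{M,0}(a)$, and set
\[Y=\Ad((pL_M)^{-1})\log(a_0^{-1}a),\qquad t=\langle Y,X\rangle.\]
Then $Z=a_0pL_Me^Y$, with $\|Y\|\leq C$ by (\ref{upper}), and $Y=tX+O(\eps)$.

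For good $M$, the algebra $\F_0$ thus determines $[Z]$ up to boundedly many choices. Moreover $\mathfrak n((e^{tX}b)^{-1}e^Yb)\leq2$ when $\eps$ is small in terms of $K$. So (i) follows from (\ref{inv}) and (\ref{near}), since every value of $(M,N)$ contributes at least $H_K-C$ to (\ref{inv}).

Let $t'$ correspond to $a'$, and put $U=\log(a^{-1}a')$. Since $e^{tX}=I+tX$, we have for good $M$
\[|t-t'|=\|\Ad((pL_M)^{-1})U\|+O(\eps).\]
This is at most $C2^{-j}$ when $\eps$ is small in terms of $J$. It is at least $\kappa2^{-j}$ with probability at least $\eta/2$, by (\ref{branch}) and Lemma \ref{hash} applied to $p$. This proves (ii).\fin

\subsection{Proof of Proposition \ref{alt}}

Fix a large integer $k$ and set $q=4^k$. Let $J\leq CK+k$ be a multiple of $k$ such that $2^J\geq\mathfrak n(R_K)^2$ a.s. Take $X$ as in Lemma \ref{invisible}. Let $S$ be the sum of $q$ independent copies of $t$, and write again $\F_j$ for the product $\sigma$-algebras.

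Let $i+k\leq J$. Given $\F_{i+k}$, the centered version of $2^iS$ is $q^{-1/2}$ times a sum of $q$ independent centered variables bounded by $C$. By (ii) and Chebyshev's inequality, its variance lies between $\kappa$ and $C$, outside an event of probability $C/q$. The Berry--Esseen theorem then gives mass at most $C2^{-k}$ to each interval of length $2^{-k}$. Hence
\[H(\lfloor2^{i+k}S\rfloor\mid\F_{i+k})\geq k\ln2-C,\qquad H(\lfloor2^iS\rfloor\mid\F_{i+k})\leq C.\]
Thus $H(\lfloor2^{i+k}S\rfloor\mid\lfloor2^iS\rfloor,\F_0)\geq k\ln2-C$. Summing over $i=0,k,\dots,J-k$ gives
\begin{equation}\label{full}
H(\lfloor2^JS\rfloor\mid\F_0)\geq J\ln2-CJ/k.
\end{equation}

In the unimodular case, $b$ and $[e^{SX}b]$ confine $S$ to an interval of length $C/\|\Ad(b^{-1})X\|$. By (\ref{kv}), (i) and (\ref{full}),
\[H_K+q(\eps_KK+C)\geq H([e^{SX}b]\mid b,\F_0)\geq\E\ln\|\Ad(b^{-1})X\|-CJ/k-C.\]
The expectation is $\rho K+o(K)$ by {\bf F1}. Divide by $K$, and let $K$, then $k$, tend to infinity.

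In the affine case, there is $\kappa>0$ such that the $\kappa$-neighborhood of any linear hyperplane contains $X$ with probability less than $1/2$. So we can choose $X_1,\dots,X_d$ as in Lemma \ref{invisible}, with $|\det(X_1,\dots,X_d)|\geq\kappa$. Let $S_1,\dots,S_d$ be independent sums as above, and $\tau$ the translation by $v=\sum S_iX_i$.

Together, $b$ and $[\tau b]$ confine $v$ to a translate of $A(b)\B(C)$. This set meets at most $C2^{dJ}|\det A(b)|$ dyadic cubes of side $2^{-J}$. By (\ref{kv}), (i) and (\ref{full}),
\begin{align*}
H_K+dq(\eps_KK+C)\geq H([\tau b]\mid\F_0)&\geq\bar H_K+H([\tau b]\mid b,\F_0)\\
&\geq\bar H_K+K\chi-CJ/k-C.
\end{align*}
We conclude in the same way.\fin

\section{Absolute continuity of the invariant measure $m$}\label{sec4}

We return to the affine walk. The image of a density $f$ under $g$ is $g_*f=|\det A|^{-1}f\circ g^{-1}$, so that $\|g_*f\|_2=|\det A|^{-1/2}\|f\|_2$. Assertions (a), (b) and (c) of Theorem \ref{main} rest on the following inequality.

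\begin{prop}\label{ly}
In each of the cases {\rm(a)}, {\rm(b)}, {\rm(c)}, there exist $\alpha>0$ and events $\G_n$, depending on $g_1,\dots,g_n$, with $\P(\G_n)\to1$, such that the following holds. For large $n$ and all $f\in L^2$ supported in $\B(e^{\alpha n})$,
\[\big\|\E[{\bf1}_{\G_n}(R_n)_*f]\big\|_2\leq e^{-\alpha n}\|f\|_2+e^{Cn}\|f\|_1.\]
\end{prop}

\subsection{Preliminary results}

Here and in the next subsection, we write $R_n=g=(A,B)$.

\begin{lemma}\label{good}
In each of the cases {\rm(a)}, {\rm(b)}, {\rm(c)}, there exist $\theta,\sigma$ with $\theta+\sigma>\chi$ and the following property. For every $\eps>0$, there are events $\G_n\subset\bar\G_n$, depending on $g_1,\dots,g_n$, with $\P(\G_n)\to1$, such that for large $n$:
\begin{enumerate}
\item[{\rm(i)}] $|\det A|\geq e^{-n(\chi+\eps)}$ on $\G_n$;
\item[{\rm(ii)}] for each cell $D$ of $G$, lying over the cell $\bar D$ of ${\rm GL}_d(\R)$,
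\[\P(\G_n,\ g\in D)\leq e^{-n(\theta-\eps)}\,\P(\bar\G_n,\ A\in\bar D);\]
\item[{\rm(iii)}] for all unit vectors $\xi,\eta$ and all $s\in\R$,
\[\P(\bar\G_n,\ |{}^tA\xi|\leq ne^{-s})\ \P(\bar\G_n,\ |{}^tA^{-1}\eta|\leq ne^s)\leq e^{-n(\sigma-\eps)}.\]
\end{enumerate}
\end{lemma}
\noindent{\bf Proof.} The {\it information} of a discrete variable is minus the logarithm of the probability of its observed value. Let $i_n$ and $\bar\imath_n$ be the informations of $[g]$ and $[A]$, divided by $n$. They are uniformly integrable, since only $e^{Cn}$ cells occur. We use the following remark several times: if nonnegative uniformly integrable variables are at most $x+o(1)$ in probability, and have means at least $x-o(1)$, then they converge to $x$ in probability.

\step1 {\it The exponent $\theta$.}

With probability tending to $1$, we have $\|A\|,|B|\leq e^{\eps n}$ and (i). Over a given $\bar D$, such elements meet at most $e^{n(\chi+C\eps)}$ cells. So $i_n-\bar\imath_n\leq\chi+o(1)$ in probability. If $h_*<h$, which includes case (a), Proposition \ref{alt} gives $i_n-\bar\imath_n\to\chi$. We then set $\theta=\chi$.

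If $h_*\geq h$, then $i_n\to h$ by (\ref{smb}). By the integration formula in Cartan coordinates, the matrices whose singular values are within a factor $e^{\eps n}$ of the $e^{n\gamma_i}$ meet at most $e^{n(\rho+C\eps)}$ cells. So $\bar\imath_n\leq\rho+o(1)$ in probability. In case (c) we set $\theta=h-\rho\geq\chi$.

In case (b) with $h_*\geq h$, let $h'$ be the common entropy of the two unimodular walks, and $h_0=\min(h',\rho)$. Since $|\ln|\det A||\leq Cn$, we also have $\bar\imath_n\leq h'+o(1)$ in probability. We set $\theta=h-h_0$.

In all cases, $i_n-\bar\imath_n\geq\theta-o(1)$ in probability.

\step2 {\it The exponent $\sigma$.}

If $-s\leq n(\gamma_1+\gamma_d)/2$, the first probability in (iii) is exponentially small by {\bf F1}. Otherwise the second one is. So (iii) holds for some $\sigma>0$, with $\bar\G_n$ the whole space. This suffices when $\theta\geq\chi$.

It remains to obtain $\sigma=h_0$ in case (b). By Proposition \ref{alt} and the bounds of Step 1, the normalized information of the cell of each unimodular walk tends to $h_0$ in probability. So, with probability tending to $1$, the following holds at all times $n'=\lfloor j\eps n\rfloor$, $1\leq j\leq1/\eps$. The normalized matrix $A_1\cdots A_{n'}$ lies in a cell of mass at most $e^{-n'(h_0-\eps)}$. Its norm is within a factor $e^{\eps n}$ of $e^{\rho n'/2}$. By {\bf F3}, its major axis is within $e^{-n'(\rho-\eps)}$ of $e(A)$.

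Unimodular matrices with such a norm, and with major axis in an arc of length $Ce^{-n'(\rho-\eps)}$, meet at most $e^{C\eps n}$ cells. Hence, on this event, $e(A)$ falls in any given arc of length $e^{-x}$, $0\leq x\leq\rho n$, with probability at most $e^{-xh_0/\rho+C\eps n}$. The inverse walk, read in reverse order, gives the same bound for $e(A^{-1})$.

Let $\bar\G_n$ be the intersection of these two events with the events $\|A\|\geq e^{n(\gamma_1-\eps)}$ and $\|A^{-1}\|\geq e^{-n(\gamma_2+\eps)}$. We have $|{}^tA\xi|\geq\|A\|\,|\langle\xi,e(A)\rangle|$, and likewise for $A^{-1}$. So the two events in (iii) confine $e(A)$ and $e(A^{-1})$ to arcs of lengths $e^{-x}$ and $e^{-x'}$, with $x+x'\geq n(\rho-3\eps)$. This inequality persists when $x$ and $x'$ are truncated to $[0,\rho n]$. After renaming $\eps$, we get (iii) with $\sigma=h_0$, and $\theta+\sigma=h>\chi$.

\step3 {\it The event $\G_n$.}

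Let $\G_n$ be the part of $\bar\G_n$ where (i) holds, where $i_n-\bar\imath_n\geq\theta-\eps/2$, and where $\P(\bar\G_n\mid[A])\geq1/2$. Its probability tends to $1$, and (ii) holds.\fin

The next lemma controls the excursions of the chain.

\begin{lemma}\label{growth}
Assume hypotheses {\bf H}. Then $m(\B(e^t))\leq Ct^C$ for $t\geq1$. Moreover, for each ball $\mathcal K$,
\[\int_{|y|>\exp N^{3/5}}\P(R_Ny\in\mathcal K)\,m(\dd y)\leq C_{\mathcal K}\,e^{-\kappa N^{1/5}}.\]
\end{lemma}
\noindent{\bf Proof.} Let $k=\lfloor\eps t^2\rfloor$, with $\eps$ small and $t$ large. By {\bf F2} and (\ref{transl}), with probability at least $1/8$,
\[\|A(R_k)\|\leq e^{-\kappa\sqrt k}\qquad\text{and}\qquad|B(R_k)|\leq e^{t/4}.\]
A product of boundedly many such maps sends $\B(e^t)$ into $\B(e^{t/2})$. By invariance, $m(\B(e^t))\leq Cm(\B(e^{t/2}))$, and the first assertion follows.

Suppose $\gamma_1=0$. If $|y|\geq e^t$ and $t\geq N^{3/5}$, then {\bf F2} and (\ref{transl}) give $\P(R_Ny\in\mathcal K)\leq C_{\mathcal K}e^{-\kappa t^2/N}$. We sum this over the annuli $e^t\leq|y|<e^{t+1}$.

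Suppose $\gamma_1<0$. Then $R_ny$ converges a.s.\ to $Z=\sum_kA_1\cdots A_{k-1}B_k$. By Fatou's lemma $m$ is finite, hence proportional to the law of $Z$. Finally, {\bf F2} gives $\P(|Z|>e^t)\leq Ce^{-\kappa t}$.\fin

\subsection{Proof of Proposition \ref{ly}}

Take $\G_n$ from Lemma \ref{good}, with $\eps$ small, and let $f$ be supported in $\B(e^{\eps n})$.

\step1 {\it Decomposition in frequency.}

Let $\Lambda=e^{C_0n}$ with $C_0$ large. Set $\omega(\eta)=\min(1,(|\eta|/\Lambda-1)^+)$ and $\beta(x)=(1-|x|)^+$. For $s\in\mathbb Z$, define
\[\widehat{f_0}=(1-\omega)\hat f,\qquad\widehat{f_{A,s}}(\eta)=\omega(\eta)\,\beta\Big(\ln\frac{|{}^tA^{-1}\eta|}{|\eta|}-s\Big)\hat f(\eta).\]
Then $f=f_0+\sum_{|s|\leq Cn}f_{A,s}$ and $\|g_*f_0\|_2\leq e^{Cn}\|f\|_1$.

The multiplier defining $f_{A,s}$ has Lipschitz constant at most $C\mathfrak n(g)^2/\Lambda$. Let $\psi$ be a dilate of a fixed smooth cutoff with values in $[0,1]$, equal to $1$ on $\B(e^{\eps n})$ and supported in $\B'=\B(2e^{\eps n})$. Since $f=\psi f$, the function $(1-\psi)f_{A,s}$ is the commutator of the multiplier and $\psi$, applied to $f$. As $\int|\zeta|\,|\hat\psi(\zeta)|\,\dd\zeta\leq C$, Young's inequality bounds its norm by $C\mathfrak n(g)^2\Lambda^{-1}\|f\|_2$. For $C_0$ large, we get
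\begin{equation}\label{comm}
\|g_*((1-\psi)f_{A,s})\|_2\leq e^{-n}\|f\|_2.
\end{equation}

\step2 {\it Estimate for a fixed $s$.}

Let $\|\varphi\|_2=1$. For each cell $\bar D$, fix $A_{\bar D}\in\bar D$. Let $\varphi_{\bar D,s}$ be the orthogonal projection of $\varphi$ on the frequencies $\xi$ with $|{}^tA_{\bar D}\xi|\leq Ce^{-s}|\xi|$. For a suitable $C$, this cone contains the spectrum of $g_*f_{A,s}$ whenever $A\in\bar D$. By (\ref{comm}) and (i), on $\G_n$,
\[|\langle g_*f_{A,s},\varphi\rangle|\leq e^{n(\chi+\eps)/2}\,\|f_{A,s}\|_2\,\|{\bf1}_{g\B'}\varphi_{[A],s}\|_2+e^{-n}\|f\|_2.\]
By Plancherel's formula,
\[\E\big[{\bf1}_{\G_n}\|f_{A,s}\|_2^2\big]\leq\|f\|_2^2\sup_{|\eta|=1}\P(\bar\G_n,\ |{}^tA^{-1}\eta|\leq ne^s).\]
For fixed $x$ and $\bar D$, the elements $g$ with $A\in\bar D$ and $x\in g\B'$ meet at most $e^{C\eps n}$ cells. By (ii), and Plancherel's formula again,
\begin{align*}
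\E\big[{\bf1}_{\G_n}\|{\bf1}_{g\B'}\varphi_{[A],s}\|_2^2\big]
&\leq e^{-n(\theta-C\eps)}\sum_{\bar D}\P(\bar\G_n,\ A\in\bar D)\,\|\varphi_{\bar D,s}\|_2^2\\
&\leq e^{-n(\theta-C\eps)}\sup_{|\xi|=1}\P(\bar\G_n,\ |{}^tA\xi|\leq ne^{-s}).
\end{align*}
The Cauchy--Schwarz inequality and (iii) now give
\[\big\|\E[{\bf1}_{\G_n}g_*f_{A,s}]\big\|_2\leq\big(e^{n(\chi-\theta-\sigma+C\eps)/2}+e^{-n}\big)\|f\|_2.\]
Since $\theta+\sigma>\chi$, it remains to take $\eps$ small and to sum over the $O(n)$ values of $s$.\fin

\subsection{Proof of Theorem \ref{main} (a), (b) and (c)}

Cut time into consecutive blocks of lengths $n_j=j^2$, ending at the times $N_j\sim j^3/3$. Block $j$ is {\it bad} if its letters do not satisfy $\G_{n_j}$.

Fix a ball $\mathcal K$, a small $\eps>0$ and large integers $k_0<k$. Put $N=N_k$. We work under the measure $\M=\P\otimes m$, whose second coordinate is denoted by $y$, and we set $y_i=g_{i+1}\cdots g_Ny$. By invariance, $(g_1,\dots,g_i,y_i)$ has distribution $\mu^{\otimes i}\otimes m$.

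\step1 {\it Removal of a set of small measure.}

Let $\Omega_k$ be the set on which:
\begin{itemize}
\item $|y_{N_j}|\leq\exp N_j^{3/5}$ for $k_0\leq j\leq k$;
\item for $k_0\leq j\leq k$, at most $\eps j$ blocks with index in $(k_0,j]$ are bad;
\item $\|A_{i+1}\cdots A_N\|\leq\exp N^{3/5}$ for all $i<N$.
\end{itemize}
The blocks are independent and $\P(\G_n)\to1$. So the second condition fails at $j$ with $\P$-probability at most $Ce^{-\kappa j}$. The third is controlled by {\bf F2}. On the set $|y_{N_j}|\leq\exp N_j^{3/5}$, passing from $\P$ to $\M$ costs a factor at most $CN_j^C$, by Lemma \ref{growth}. That lemma also controls the first condition. Hence, uniformly in $k$,
\begin{equation}\label{lost}
\M(y_0\in\mathcal K,\ \Omega_k^c)\leq\eta(k_0),\qquad\text{where }\eta(k_0)\to0.
\end{equation}

Let $\tilde y=y+\exp(-N^{2/3})z$, with $z$ independent and uniform in $\B(1)$, and set $\tilde y_i=g_{i+1}\cdots g_N\tilde y$. On $\Omega_k$, $\max_i|\tilde y_i-y_i|\to0$ uniformly as $k\to+\infty$. Since $N_j^{3/5}=o(n_j)$, we also have $|\tilde y_{N_j}|\leq e^{\alpha n_j}$ on $\Omega_k$ for $k_0\leq j\leq k$.

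\step2 {\it An $L^2$ bound independent of $k$.}

For $k_0\leq j\leq k$ and an integer $b\geq0$, let $E_{j,b}$ be the set on which, for all $j\leq i\leq k$,
\[|y_{N_i}|\leq\exp N_i^{3/5},\qquad|\tilde y_{N_i}|\leq e^{\alpha n_i},\qquad b+\#\{\text{bad blocks in }(j,i]\}\leq\eps i.\]
This set does not depend on the first $j$ blocks, and $\Omega_k\subset E_{k_0,0}$. Let $f_{j,b}$ be the density of $\tilde y_{N_j}$ on $E_{j,b}$. It is supported in $\B(e^{\alpha n_j})$ and it vanishes if $b>\eps j$. Moreover $\|f_{j,b}\|_1\leq CN_j^C$ and $\|f_{k,b}\|_2\leq e^{Ck^2}$.

Distinguish according to whether block $j$ is bad. Proposition \ref{ly} gives
\[\|f_{j-1,b}\|_2\leq e^{-\alpha n_j}\|f_{j,b}\|_2+e^{Cn_j}\|f_{j,b+1}\|_2+e^{Cn_j}.\]
Iterate this inequality from $(k_0,0)$. The paths that reach level $j$ with $b\leq\eps j$ have total weight at most
\[2^j\exp\big(-\alpha(N_j-N_{k_0})+(C+\alpha)\eps j^3\big)\leq C(k_0)e^{-\alpha j^3/6},\]
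provided $\eps$ is small. This dominates the terms $e^{Cj^2}$, so $\|f_{k_0,0}\|_2\leq C(k_0)$. The density of $\tilde y_0$ on $\Omega_k$ therefore has $L^2$ norm at most $C'(k_0)$.

\step3 {\it Conclusion.}

Let $0\leq\varphi\leq1$ be continuous and supported in $\mathcal K$. Letting $k\to+\infty$, we deduce from (\ref{lost}) and Step 2 that
\[m(\varphi)\leq\eta(k_0)+C'(k_0)\|\varphi\|_2.\]
So every compact Lebesgue null set in the interior of $\mathcal K$ has $m$-measure at most $\eta(k_0)$. Since $k_0$ and $\mathcal K$ are arbitrary, $m$ is absolutely continuous.\fin

\subsection{Proof of Theorem \ref{main} (d)}

Choose $\eps>0$ with $h+4\eps<\chi$, and $n$ with $H(\mu^n)\leq n(h+\eps)$. For $N$ a multiple of $n$, let
\[F_N=\{g:\mu^N\{g\}\geq e^{-N(h+2\eps)},\ |\det A(g)|\leq e^{-N(\chi-\eps)}\}.\]
The mass $\mu^N\{R_N\}$ is at least the product of the masses of the $N/n$ successive blocks. Hoeffding's inequality thus gives $\P(R_N\notin F_N)\leq Ce^{-\kappa N}$.

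The set $E_N=\bigcup_{g\in F_N}g\B(\exp N^{3/5})$ has Lebesgue measure at most $C\exp(-\eps N+dN^{3/5})$. By invariance and Lemma \ref{growth}, $m(\mathcal K\setminus E_N)\to0$ for every ball $\mathcal K$. Hence $m$ is singular.\fin

\subsection{Appendix: proof of Lemma \ref{hash}}

In Steps 1 and 2, $R_n$ is the affine walk. Step 2 adapts the passage from subvarieties to subgroups used in the theory of expanders; see for instance \cite{Va1}.

\step1 {\it Uniformly in $x,x'\in\R^d$,}
\begin{equation}\label{point}
\P(|R_nx-x'|\leq e^{-Cn})\leq Ce^{-\kappa n}.
\end{equation}

The only proper nonzero $G$-invariant subspace of $\R^{d+1}$ is $\R^d$. The inverse walk has top exponent $-\gamma_d>0$ on both spaces. By the theorem of Furstenberg and Kifer \cite{FK}, when no nonzero invariant subspace has a smaller top exponent, $\frac1k\E\ln|R_k^{-1}v|$ converges to the top exponent uniformly on the unit sphere. Hence $\E|R_k^{-1}v|^{-s}\leq Ce^{-\kappa k}|v|^{-s}$ for some small $s>0$.

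Take $k=\lfloor n/2\rfloor$ and $l=\lfloor\eps n\rfloor$, with $\eps$ small. Outside an exponentially small event, $z=R_k^{-1}x'$ satisfies $|z|\geq e^{\kappa n}$. Also
\[R_{k+l}^{-1}x'=A_{k+l}^{-1}\cdots A_{k+1}^{-1}z+O(e^{C\eps n}).\]
Put $z'=g_{k+l+1}\cdots g_nx$, and apply {\bf F1} with a unit form that vanishes at $z'$. Outside an exponentially small event, $|R_{k+l}^{-1}x'-z'|\geq1$. Applying $R_{k+l}$ gives (\ref{point}).

\step2 {\it Let $\mathcal E$ be the space of functions on $G$ spanned by $1$ and the coefficients of $g\mapsto\Ad(g^{-1})$, with any norm. For $n$ large and all nonzero $f\in\mathcal E$,}
\begin{equation}\label{poly}
\P(|f(R_n)|\leq e^{-Cn}\|f\|)\leq e^{-\kappa n}.
\end{equation}

Otherwise there are $n_k\geq k$ and unit $f_k\in\mathcal E$ with $\P(|f_k(R_{n_k})|\leq e^{-kn_k})\geq e^{-n_k/k}$. We take all limits along a nonprincipal ultrafilter. Consider the ring of real sequences with $\lim n_k^{-1}\ln|x_k|<+\infty$. Its quotient by the ideal where this limit is $-\infty$ is a field $\K$ containing $\R$.

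Call {\it heavy} a sequence $E$ of Borel sets $E_k\subset{\rm supp}\,\mu^{m_k}$ such that $0<\lim m_k/n_k\leq1$ and $\lim n_k^{-1}\ln\mu^{m_k}(E_k)=0$. A sequence of points of the $E_k$ defines an element of $G(\K)$, which we call a point of $E$. By {\bf F1} and (\ref{point}):
\begin{enumerate}
\item[(1)] no finite product of coefficients $\phi(Av)$ of the standard or adjoint representation of ${\rm GL}_d$, with $\phi$ and $v$ nonzero over $\K$, vanishes on a heavy set;
\item[(2)] no heavy set lies in $\{g:gx=x'\}$, for $x,x'\in\K^d$.
\end{enumerate}

Let $F\subset\mathcal E\otimes\K$ be a subspace of maximal dimension that vanishes on some heavy set $E$. By assumption $F\neq0$. Split each word of length $m_k$ into two halves, and set $E^g=\{g':gg'\in E\}$. By the Cauchy--Schwarz inequality, the mean mass of $E_k^g\cap E_k^{g_0}$, over independent first halves $g$ and $g_0$, is at least $\mu^{m_k}(E_k)^2$. So there are $g_0$ and a heavy set $E'$ such that $E^g\cap E^{g_0}$ is heavy for every point $g$ of $E'$.

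The spaces $\{f(g\,\cdot):f\in F\}$ and $\{f(g_0\,\cdot):f\in F\}$ both vanish on this intersection. By maximality they are equal. Thus $E'\subset Sg_0$, where $S$ is the algebraic subgroup that stabilizes $F$ under left translation.

Let $\mathfrak s$ be the Lie algebra of $S$. Its image under $U\mapsto U^\circ$ is $S$-invariant, so by (1) it is $0$ or $\mathfrak{sl}_d$. If it were $0$, then $S$ would have finite image in ${\rm PGL}_d$, which also contradicts (1). So it is $\mathfrak{sl}_d$, and $\mathfrak s\cap\K^d$ is $0$ or $\K^d$. If this intersection were $0$, then $[\mathfrak s,\mathfrak s]\simeq\mathfrak{sl}_d$. By complete reducibility on $\K^{d+1}$, these vector fields would have a unique common zero. It would be fixed by $S$, contradicting (2).

Hence $S\supset{\rm SL}_d\ltimes\K^d$, and each $f\in F$ vanishes on a whole level set of $\det A$, over an algebraic closure of $\K$. By (\ref{ad}), $f=f_0+f_1$, with $f_0$ and $f_1$ homogeneous in $A$ of degrees $0$ and $-1$. Multiplying $A$ by a nontrivial $d$-th root of unity shows that both vanish on this level set. By homogeneity they vanish everywhere. So $F=0$, a contradiction.

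\step3 {\it Conclusion.}

In the affine case, choose a unit vector $\xi$ such that $|A(P)^{-1}v|\geq w(P)|\langle\xi,v\rangle|$ for all $v$. Choose $x\in\B(1)$ such that $y=Px$ satisfies $1+|y|\geq\kappa\|P\|$. Evaluating vector fields at $x$, we get $\|\Ad((gP)^{-1})U-V\|\geq\kappa w(P)|f(g)|$, where
\[f(A,B)=\langle\xi,A^{-1}U^\circ Ay\rangle+\langle\xi,A^{-1}U(B)\rangle+\text{constant}.\]
The three terms lie in independent subspaces of $\mathcal E$. The first is nonzero when $U^\circ$ and $y$ are nonzero, because $\mathfrak{sl}_d$ is irreducible and $d\geq2$. The second is nonzero when $U\neq0$. By homogeneity and compactness,
\[w(P)\|f\|\geq\kappa w(P)\big(|y|\,\|U^\circ\|+\|U\|\big)\geq\kappa|U|_P,\]
and (\ref{poly}) applies.

In the unimodular case, $\|\Ad(P^{-1})W\|\geq\kappa w(P)|\phi(W)|$ for some unit form $\phi$ on $\mathfrak{sl}_2$. We apply (\ref{poly}) to $\phi(A^{-1}UA)$ plus a constant. For the inverse walk we use $\phi(AUA^{-1})$ instead, which lies in $\mathcal E$ because the trace form is invariant.\fin

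\end{document}
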